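\documentclass[a4paper,11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathscr{A}}
\newcommand{\BT}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Gt}{\tilde{G}}
\newcommand{\Pt}{\tilde{P}}
\newcommand{\Pbar}{\overline{P}}
\newcommand{\Nbar}{\overline{N}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\har}{\mathrm{har}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
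\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\begin{document}

{\Large\bf Harmonic chains on the Bruhat-Tits building and\\ supersingular representations in equal characteristic}\\[4ex]
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Let $G$ be the group of rational points of a split connected reductive group of semisimple rank $d\geq 1$ over a local field of characteristic $p$. We determine the irreducible admissible mod-$p$ representations of $G$ which can be resolved by finitely generated compactly induced representations. They are precisely the subquotients of principal series. The others do not even embed into a representation having such a resolution in degrees $\leq d$. In particular, no supersingular representation has a Schneider-Stuhler resolution. The proof rests on a cuspidality property of supersingular representations with respect to unipotent lattices. The same property shows that an irreducible admissible mod-$p$ automorphic representation over a function field is supersingular at every place as soon as it is supersingular at one.

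\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $K$ be a nonarchimedean local field of residue characteristic $p$, let $G=\GG(K)$ for a split connected reductive group $\GG$ of semisimple rank $d\geq 1$, and let $\BT$ be the semisimple Bruhat-Tits building of $G$. By a theorem of Schneider and Stuhler, every irreducible complex smooth representation of $G$ is resolved by the oriented chain complex of an equivariant coefficient system on $\BT$ with finite dimensional stalks (cf.\ \cite{SS}, Theorem II.3.1). Much of the homological theory of complex representations flows from this fact.

Now let the coefficient field $R$ be algebraically closed of characteristic $p$. In \cite{Koh}, Kohlhaase began a systematic study of coefficient systems in this setting. He attached a coefficient system $\F(M)$ to every module $M$ over the pro-$p$ Iwahori-Hecke algebra and proved that its chain complex is acyclic if $d=1$. Behind this work lies a basic question: which irreducible admissible $R$-linear representations have a resolution in the style of Schneider and Stuhler? To make the question independent of any particular construction, say that a representation is of type $\FP_n$ if it has a resolution whose terms in degrees $\leq n$ are compactly induced from finite dimensional representations (cf.\ Definition \ref{FP}). Type $\FP_1$ means finite presentation.

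The answer is known for $\GL_2(K)$. All irreducible admissible representations are finitely presented if $K=\mathbb{Q}_p$. For other fields the supersingular ones are not. This is due to Hu if $K$ has characteristic $p$, and to Schraen and Wu if $K$ has characteristic zero (cf.\ \cite{Hu}, \cite{Sch}, \cite{Wu}). These proofs use that $\BT$ is a tree. In higher rank, Ollivier resolved the principal series of $\GL_n(K)$ in \cite{Oll}. It is also known that certain universal supersingular quotients for $p$-adic $\GL_n$ are not admissible (cf.\ \cite{FLLMR}). This, however, concerns one particular presentation and not the existence of some other one.

In this article we answer the question for all split groups when $K$ has characteristic $p$. Our main result is Theorem \ref{main}. It says that \emph{for an irreducible admissible representation $\pi$ of $G$ the following are equivalent: $\pi$ is of type $\FP_\infty$; $\pi$ embeds into some smooth representation of type $\FP_d$; $\pi$ is a subquotient of a principal series representation.} There is no restriction on $p$, on the root system or on the weights of $\pi$. For $G=\GL_2(K)$ this contains Hu's theorem. In general it shows that no acyclic coefficient system with finite dimensional stalks produces an admissible supersingular representation, not even as a subrepresentation of its homology (cf.\ Corollary \ref{no_SS}).

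The obstruction is found in the top degree of the building. In \S\ref{bounded_chains} we consider harmonic functions on the set of chambers with values in a representation $V$. We call such a function bounded if its values, transported back to a fixed chamber $C$, span a finite dimensional space. The values at $C$ of all bounded harmonic functions form a subspace $V^\har$ of $V$. If $V$ is of type $\FP_d$ then $V^\har$ is finite dimensional (cf.\ Proposition \ref{finite_har}). If $V$ is supersingular then $V^\har=V$ (cf.\ Theorem \ref{poincare}). To prove this we multiply the fundamental class of an apartment by an arbitrary vector and sum over an arithmetic subgroup of $G$. The resulting Poincar\'e series has finite support modulo that subgroup, because every vector of $V$ is killed by the traces of all large finite subgroups of a unipotent lattice (cf.\ Theorem \ref{traces}).

The vanishing of these traces is a version for infinite dimensional representations of Teitelbaum's observation that harmonic cocycles in characteristic $p$ are automatically cuspidal (cf.\ \cite{Tei}). It is also close in spirit to Hauseux's theorem on the exactness of ordinary parts in equal characteristic (cf.\ \cite{Hau}). The use of the top dimensional cells is modelled on Brown's finiteness criterion for groups (cf.\ \cite{Bro}), and the appearance of the bound $d$ parallels the rank theorem for arithmetic groups over function fields (cf.\ \cite{BKW}). In \S\ref{section_3} we pass from supersingular to arbitrary irreducible admissible representations and construct resolutions for the subquotients of principal series.

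In \S\ref{section_4} we apply Theorem \ref{traces} to mod-$p$ automorphic forms on a split group over a global function field. We show that a space of eigenforms which is ordinary at one place contains no admissible supersingular representation at any other place (cf.\ Theorem \ref{global}). It follows that the local components of an irreducible admissible automorphic representation are either all supersingular or all not (cf.\ Corollary \ref{all_places}). For example, the mod-$p$ eigenspace of a generically ordinary elliptic curve contains no admissible supersingular representation of $\GL_2$, even at a place of supersingular reduction (cf.\ Corollary \ref{GL2}).

Two things are not proved here. For $d\geq 2$ we do not decide whether a supersingular representation can be finitely presented. And our negative results say nothing about fields of characteristic zero, over which unipotent groups have no lattices.\\

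{\bf Notation and conventions.} From now on $K=k((\varpi))$ for a finite field $k$ of characteristic $p$, and $\oo=k[[\varpi]]$. The field $R$ is algebraically closed of characteristic $p$. All representations are smooth and $R$-linear. We view $\GG$ as a split group over $k$, fix a split maximal torus with group of $K$-points $T$ and root system $\Phi$, and denote by $x_\alpha:K\to G$ the root homomorphisms. The center of $G$ is $Z$. Smooth and compact induction are denoted by $\Ind$ and $\ind$, and $D(G)$ is the derived category of representations of $G$. If $H'\subseteq H$ has finite index and fixes a vector $v$ then $\tr_{H/H'}v=\sum_{h\in H/H'}hv$. We write $\tr_H$ if $H'=1$. A principal series representation is a representation induced from a character of a Borel subgroup. An irreducible admissible representation is supersingular if it is not a subquotient of a representation induced from an irreducible admissible representation of the Levi quotient of a proper parabolic subgroup. By \cite{AHHV} this agrees with the definition through Hecke algebras.

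\section{A reminder on buildings and induced representations}

\subsection{Coefficient systems and finiteness conditions}

We refer to \cite{Tit} for the building. Let $\A\subseteq\BT$ be the apartment of $T$ with its origin $x_0$. The element $x_\alpha(a)$ fixes $y\in\A$ if and only if $\val(a)+\alpha(y)\geq 0$. We fix a chamber $C\subseteq\A$ with vertex $x_0$. The stabilizer of a face $F$ in $G$ is denoted by $P_F^\dagger$. It is open and compact modulo $Z$.

Let $\tilde{\GG}$ be the simply connected cover of the derived group of $\GG$ and let $\Gt=\tilde{\GG}(K)$. It acts on every representation of $G$, and we identify its root subgroups with those of $G$. The closure $\overline{C}$ is a strict fundamental domain for the action of $\Gt$ on $\BT$. The stabilizer $\Pt_F\subseteq\Gt$ of a face $F$ is compact and open and fixes $F$ pointwise. We may therefore orient all faces in a $\Gt$-invariant way, and we fix such orientations.

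Let $V$ be a representation of $\Gt$ and let $E\subseteq V$ be a $\Pt_C$-stable subspace. Setting $(\F_E)_{gF}=g\cdot R[\Pt_F]E$ for $g\in\Gt$ and $F\subseteq\overline{C}$ defines a $\Gt$-equivariant subsystem $\F_E$ of the constant coefficient system with value $V$. Its oriented chain complex $\C_\bullet(E)$ has the terms
\[
\C_i(E)=\bigoplus_{F\subseteq\overline{C},\;\dim F=i}\ind_{\Pt_F}^{\Gt}(R[\Pt_F]E).
\]
Since $\BT$ is contractible, $\C_\bullet(V)\to V$ is a resolution. Moreover, $\C_\bullet(V)$ is the filtered union of the complexes $\C_\bullet(E)$ with $E$ finite dimensional.

\begin{defin}\label{FP}
A representation of $G$ is \emph{standard} if it is a finite direct sum of representations $\ind_J^G(\sigma)$, where $J\supseteq Z$ is open and compact modulo $Z$ and $\sigma$ is finite dimensional. A representation $V$ is \emph{of type $\FP_n$} if there is an exact sequence $Q_n\to\cdots\to Q_0\to V\to 0$ with all $Q_i$ standard. It is \emph{of type $\FP_\infty$} if it has a resolution by standard representations. It is \emph{perfect} if all functors $\Ext^i_G(V,\cdot)$ commute with filtered colimits.
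\end{defin}

The terms of the chain complex of a $G$-equivariant coefficient system with finite dimensional smooth stalks are standard. In particular, every finite dimensional representation is of type $\FP_\infty$, as one sees from the constant system.

\begin{lem}\label{perfect}
\begin{enumerate}[label=(\roman*),wide]
\item If two terms of a short exact sequence are perfect then so is the third. A representation with a resolution by perfect representations is perfect.
\item If $J$ is open and compact modulo $Z$ and if $\sigma$ is finite dimensional then $\ind_J^G(\sigma)$ is perfect.
\item A perfect representation is finitely generated. If it has a central character then it is of type $\FP_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from the five lemma and from the first quadrant spectral sequence of the resolution. As for (ii), we have $\Ext^i_G(\ind_J^G(\sigma),W)=H^i(J,\sigma^*\otimes W)$. The group $J$ is an extension of a finitely generated free abelian group by a profinite group, and the cohomology of either commutes with filtered colimits. In (iii), finite generation is seen by writing $V$ as the union of its finitely generated subrepresentations. If $V$ has a central character then it is a quotient of a standard representation with the same central character. The kernel is perfect by (i) and (ii), and we iterate.
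\end{proof}

\begin{lem}\label{section}
If $V$ is of type $\FP_d$ then there is a finite dimensional $\Pt_C$-stable subspace $E_0\subseteq V$ such that the augmentation $\C_\bullet(E_0)\to V$ has a section in $D(\Gt)$.
\end{lem}
\begin{proof}
We have $G=\Gt P_C^\dagger$. By the Mackey decomposition, a standard representation of $G$ is therefore standard as a representation of $\Gt$. Let $Q=[Q_d\to\cdots\to Q_0]$ be as in Definition \ref{FP} and let $A=\ker(Q_d\to Q_{d-1})$. There is a distinguished triangle $A[d]\to Q\to V$.

By Lemma \ref{perfect} (ii) and d\'evissage, $\Hom_{D(\Gt)}(Q,\cdot)$ commutes with filtered colimits of complexes concentrated in homological degrees $0,\ldots,d$. Hence $Q\to V\cong\C_\bullet(V)$ lifts to a morphism $Q\to\C_\bullet(E_0)$ with $E_0$ finite dimensional. Since $\C_\bullet(E_0)$ vanishes in homological degrees $>d$, we have
\[
\Hom_{D(\Gt)}(A[d],\C_\bullet(E_0))=\Hom_{\Gt}(A,H_d(\C_\bullet(E_0))).
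\]
This is zero because $H_d(\C_\bullet(E_0))\subseteq H_d(\C_\bullet(V))=0$. Thus the lift factors through a morphism $V\to\C_\bullet(E_0)$. Its composition with the augmentation is the identity, as one checks on $H_0(Q)=V$.
\end{proof}

\subsection{Parabolic induction and ordinary parts}\label{ordinary}

Let $P=LN$ be a parabolic subgroup with $T\subseteq L$ and let $\Pbar=L\Nbar$ be its opposite. Choose a cocharacter $\mu$ of $T$ such that $\langle\alpha,\mu\rangle$ is zero for the roots of $L$ and positive for the roots of $N$. Put $z=\mu(\varpi)$ and $N_n=z^{-n}N(\oo)z^n$ for $n\geq 0$. These compact open subgroups increase and exhaust $N$. For any representation $V$ of $G$ we have the Hecke operator
\[
h:V^{N_0}\to V^{N_0},\qquad h(v)=\sum_{u\in N_0/zN_0z^{-1}}uzv.
\]
It satisfies $h^n(v)=z^n\tr_{N_n/N_0}v$.

\begin{defin}
We call $V$ \emph{$P$-nilpotent} if $h$ is locally nilpotent on $V^{N_0}$. Equivalently, for all $m\geq 0$ and $v\in V^{N_m}$ we have $\tr_{N_n/N_m}v=0$ for $n\gg 0$.
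\end{defin}

For a representation $\tau$ of $L$, the functions in $\Ind_{\Pbar}^G(\tau)$ supported on the big cell form a $P$-subrepresentation $\C_c^\infty(N,\tau)$. We normalize the identification so that $(nmf)(n')=m\cdot f(m^{-1}n^{-1}n'm)$ for $n,n'\in N$ and $m\in L$. This subspace generates $\Ind_{\Pbar}^G(\tau)$ over $G$, because the translates of the big cell cover $\Pbar\backslash G$.

\begin{lem}\label{injective}
Let $\tau$ be an irreducible admissible representation of $L$ and let $\pi$ be a non-zero quotient of $\Ind_{\Pbar}^G(\tau)$. For any compact open subgroup $N'\subseteq N$ the map $\tau\to\pi$ sending $s$ to the image of $1_{N'}\otimes s$ is injective.
\end{lem}
\begin{proof}
Suppose that $1_{N'}\otimes s$ maps to zero. Since $z$ acts on $\tau$ by a scalar, so do all $1_{nz^jN'z^{-j}}\otimes s$ with $n\in N$ and $j\geq 0$. These span $\C_c^\infty(N,R)\otimes s$. The vectors $s$ for which this space maps to zero form a subrepresentation of $\tau$. It is proper because $\C_c^\infty(N,\tau)$ generates $\Ind_{\Pbar}^G(\tau)$. Hence $s=0$.
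\end{proof}

We use the following result of Emerton, proved for all local fields by Vign\'eras (cf.\ \cite{Eme}, \cite{Vig}). Let $Z_L^+$ be the monoid of those central elements $t$ of $L$ for which $tN_0t^{-1}\subseteq N_0$. It acts on $V^{N_0}$ by Hecke operators. Let $\Ord_P(V)$ be the part of $\Hom_{Z_L^+}(R[Z_L],V^{N_0})$ on which the center $Z_L$ of $L$ acts locally finitely. Then $\Ord_P$ preserves admissibility and is right adjoint to $\Ind_{\Pbar}^G$ on admissible representations.

\begin{prop}\label{ord}
An irreducible admissible representation $\pi$ of $G$ fails to be $P$-nilpotent if and only if it is a quotient of $\Ind_{\Pbar}^G(\tau)$ for some irreducible admissible $\tau$. In this case $h$ has an eigenvector with non-zero eigenvalue in $\pi^{N_0}$.
\end{prop}
\begin{proof}
If $\pi$ is such a quotient then the image of $1_{N_0}\otimes s$ is an eigenvector as required for any $s\neq 0$, by Lemma \ref{injective}.

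Conversely, $\pi^{N_0}$ is the union of the finite dimensional spaces $\pi^J$, where $J$ runs through the products of $N_0$ with the principal congruence subgroups of $\Pbar(\oo)$. By the Iwahori decomposition these spaces are stable under $Z_L^+$. If $h$ is not nilpotent on $\pi^J$ then $Z_L^+$ has a common eigenvector on which $h$ is non-zero. Every element of $Z_L^+$ divides a power of $z$, so that all its eigenvalues are non-zero. Hence $\Ord_P(\pi)\neq 0$. This admissible representation has an irreducible subrepresentation $\tau$, for example a subrepresentation which is generated by its invariants under a fixed open pro-$p$ subgroup and for which these have minimal positive dimension. Adjunction gives a surjection $\Ind_{\Pbar}^G(\tau)\to\pi$.
\end{proof}

In particular, a supersingular representation is $P$-nilpotent for every proper $P$. Finally, we record two consequences of the classification in \cite{AHHV} (cf.\ also \cite{AHV}).

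\begin{enumerate}[label=(C\arabic*),wide]
\item Let $\chi$ be a character of a Borel subgroup $B$ and let $P(\chi)\supseteq B$ be the largest parabolic subgroup to which it extends. There are irreducible representations $I(\chi,Q)$, indexed by the parabolic subgroups $B\subseteq Q\subseteq P(\chi)$, with the following property. The representation $\Ind_Q^G(\chi)$ has finite length, and its composition factors are the $I(\chi,Q')$ with $Q\subseteq Q'\subseteq P(\chi)$, each occurring once.
\item An irreducible admissible representation which is not supersingular is a quotient of a representation induced from an irreducible admissible representation of a proper Levi subgroup, or else it is trivial on a simple factor of $\Gt$.
\end{enumerate}

\section{Harmonic chains}

\subsection{Bounded harmonic chains}\label{bounded_chains}

Throughout this subsection, $V$ is a representation of $G$ on which $Z$ acts locally finitely. This holds if $V$ is admissible or of type $\FP_0$. It implies that $P_C^\dagger$ acts locally finitely.

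With our orientations, a locally finite $d$-cycle on $\BT$ with coefficients in $V$ is the same as a function $c$ from the set of chambers to $V$ such that
\[
\sum_{D\,:\,F\subseteq\overline{D}}c(D)=0\qquad\mbox{for every face $F$ of dimension $d-1$.}
\]
We call such a function a \emph{harmonic chain}.

\begin{defin}
A harmonic chain $c$ is \emph{bounded} if the vectors $g^{-1}c(gC)$ with $g\in G$ span a finite dimensional subspace of $V$. We put
\[
V^\har=\{c(C)\;|\;c\mbox{ is a bounded harmonic chain with values in }V\}.
\]
\end{defin}

Any homomorphism $V\to V'$ maps $V^\har$ into $(V')^\har$.

\begin{rem}\label{criterion}
Let $G'\subseteq G$ be a subgroup and assume that the support of $c$ is contained in finitely many orbits $G'D_1,\ldots,G'D_r$. If the vectors $g^{-1}c(gD_i)$ with $g\in G'$ span a finite dimensional space then $c$ is bounded. Indeed, write $D_i=g_iC$. An element of $G$ carrying $C$ into the support of $c$ lies in one of the sets $G'g_iP_C^\dagger$, and $P_C^\dagger$ acts locally finitely.
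\end{rem}

\begin{prop}\label{finite_har}
If $V$ is of type $\FP_d$ then $V^\har$ is finite dimensional.
\end{prop}
\begin{proof}
Let $\Omega=\C_c^\infty(\Gt,R)$ with the action of $\Gt$ by left translation. As a representation of a compact open subgroup, $\Omega$ is induced from the trivial subgroup and hence is injective. By Frobenius reciprocity, the terms of the complexes $\C_\bullet(E)$ are therefore acyclic for $\Hom_{\Gt}(\cdot,\Omega)$. It follows that
\[
\mathcal{Q}(E):=\Hom_{D(\Gt)}(\C_\bullet(E),\Omega[d])
\]
is the cokernel of $\Hom_{\Gt}(\C_{d-1}(E),\Omega)\to\Hom_{\Gt}(\C_d(E),\Omega)=\Hom_{\Pt_C}(E,\Omega)$. Using the injectivity of $\Omega$ over $\Pt_C$ once more, we see that $\mathcal{Q}(V)\to\mathcal{Q}(E)$ is surjective for every $E$. If $E_0$ is as in Lemma \ref{section} then $\mathcal{Q}(V)\to\mathcal{Q}(E_0)$ is also injective. Consequently, $\mathcal{Q}(E)\to\mathcal{Q}(E_0)$ is bijective whenever $E\supseteq E_0$.

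Let $E$ be finite dimensional. For a finite dimensional representation $W$ of $\Pt_F$ we have $\Hom_{\Pt_F}(W,\Omega)=\ind_{\Pt_F}^{\Gt}(W^*)$. Hence $\mathcal{Q}(E)$ is the cokernel of the coboundary map
\[
\bigoplus_{\dim F=d-1}(\F_E)_F^*\longrightarrow\bigoplus_{\dim D=d}(\F_E)_D^*.
\]
Its linear dual is the space of all harmonic chains $c$ with $c(gC)\in gE$ for all $g\in\Gt$, and the dual of $\mathcal{Q}(E)\to\mathcal{Q}(E_0)$ is the inclusion of these spaces. Every bounded harmonic chain belongs to such a space for some finite dimensional $E\supseteq E_0$. It therefore belongs to the one for $E_0$. Thus $V^\har\subseteq E_0$.
\end{proof}

\subsection{Traces along unipotent lattices}

We keep the notation of \S\ref{ordinary}. For $j\geq 1$ let $N^j$ be the subgroup of $N$ generated by the root subgroups with $\langle\alpha,\mu\rangle\geq j$, and put $N_n^j=N^j\cap N_n$. Then $N^1=N$, $[N,N^j]\subseteq N^{j+1}$, and $N^j=1$ for large $j$. By a \emph{lattice} in $N$ we mean a discrete subgroup $\Lambda$ such that $\Lambda\cap N^j$ is cocompact in $N^j$ for all $j$. The groups $\Lambda_n=\Lambda\cap N_n$ are finite.

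\begin{thm}\label{traces}
Let $V$ be a $P$-nilpotent representation of $G$ and let $\Lambda$ be a lattice in $N$. For every vector $v\in V$ we have $\tr_{\Lambda_n}v=0$ for $n\gg 0$.
\end{thm}
\begin{proof}
By cocompactness there is an integer $n_0$ with $N^j=(\Lambda\cap N^j)N^j_{n_0}$ for all $j$. Hence
\begin{equation}\label{fill}
N_n^j=(\Lambda_n\cap N^j)\,N_m^j\qquad\mbox{for all}\quad n\geq m\geq n_0.
\end{equation}
Put $H_n^j=\Lambda_nN_n^j$. This is a group because $N_n^j$ is normal in $N_n$. By (\ref{fill}) and since $\Lambda\cap H_m^j=\Lambda_m$, the map $\Lambda_n/\Lambda_m\to H_n^j/H_m^j$ is bijective for $n\geq m\geq n_0$. Thus the map $t_{n,m}=\tr_{\Lambda_n/\Lambda_m}$ agrees with $\tr_{H_n^j/H_m^j}$ on the invariants of $H_m^j$. We prove the following statement by induction on $j$.
\begin{center}
$(\ast_j)$\quad If $m\geq n_0$ and if $v$ is fixed by $H_m^j$ then $t_{n,m}(v)=0$ for $n\gg 0$.
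\end{center}
For large $j$ we have $H_m^j=\Lambda_m$, and the theorem follows by applying $(\ast_j)$ to $\tr_{\Lambda_m}v$. Since $H_m^1=N_m$, statement $(\ast_1)$ is our hypothesis on $V$.

Assume $(\ast_j)$ and fix $m\geq n_0$. For $n\geq m$ we have $[N_m^j,N_n]\subseteq N_n^{j+1}$, so that $N_m^j$ normalizes $H_n^{j+1}$. It follows that $N_m^j$ preserves the space $V'$ of $H_m^{j+1}$-invariants and commutes with $t_{n,m}$ on $V'$. We treat the vectors $v\in V'$ by a second induction, on the dimension of $R[N_m^j]v$.

Let $v\neq 0$ and let $W$ be the span of the vectors $(g-1)v$ with $g\in N_m^j$. Since $N_m^j$ is a pro-$p$ group, $W$ is a proper subrepresentation of the finite dimensional representation $R[N_m^j]v$. By the second induction hypothesis we can choose $n\geq m$ with $t_{n,m}(W)=0$. Then $v'=t_{n,m}(v)$ is fixed by $N_m^j$. It is also fixed by $\Lambda_n$, and hence by $H_n^j$ because of (\ref{fill}). Now $(\ast_j)$ gives $t_{n',m}(v)=t_{n',n}(v')=0$ for $n'\gg 0$. This proves $(\ast_{j+1})$.
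\end{proof}

\subsection{Poincar\'e series}

Let $\Gamma$ be the kernel of the map $\tilde{\GG}(k[\varpi^{-1}])\to\tilde{\GG}(k)$ given by $\varpi^{-1}\mapsto 0$. It is a discrete subgroup of $\Gt$, so that the stabilizer $\Gamma_D$ of any chamber $D$ is finite.

\begin{lem}\label{proper}
For any chamber $D$ the set $\{\gamma\in\Gamma\;|\;\gamma^{-1}D\subseteq\A\}$ is finite. For $D=C$ it is equal to $\{1\}$.
\end{lem}
\begin{proof}
Let $\tilde{T}$ be the maximal torus of $\Gt$ corresponding to $T$. It has finitely many orbits on the chambers of $\A$. Hence there is a compact set $\Sigma\subseteq\Gt$ such that $\gamma^{-1}D\subseteq\A$ implies $\gamma^{-1}=t\sigma$ with $t\in\tilde{T}$ and $\sigma\in\Sigma$. If $D=C$ then we may take $\Sigma=\tilde{\GG}(\oo)$, because $\Gt x_0\cap\A=\tilde{T}x_0$.

Embed $\tilde{\GG}$ into some $\SL_r$ over $k$ in such a way that $\tilde{T}$ is diagonal, and write $t=\mathrm{diag}(t_1,\ldots,t_r)$. Each row of $\gamma^{-1}$ is a non-zero vector with entries in $k[\varpi^{-1}]$ and therefore has maximum norm at least $1$. Thus the numbers $|t_i|$ are bounded below by a positive constant depending only on $\Sigma$. Since their product is $1$, they are also bounded above. Hence $\gamma$ lies in a fixed compact set, proving finiteness. If $D=C$ then the lower bound is $1$, whence $|t_i|=1$ for all $i$ and $\gamma\in\Gamma\cap\tilde{\GG}(\oo)=\{1\}$.
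\end{proof}

\begin{thm}\label{poincare}
Let $V$ be a representation of $G$ on which $Z$ acts locally finitely. If $V$ is $P$-nilpotent for every maximal proper parabolic subgroup $P\supseteq T$ then $V^\har=V$.
\end{thm}
\begin{proof}
The fundamental class of $\A$ is a harmonic chain $\varepsilon$ with values in $R$. It takes the values $\pm 1$ on the chambers of $\A$ and vanishes elsewhere. We normalize it by $\varepsilon(C)=1$. Given $v\in V$ we set
\[
c_v(D)=\sum_{\gamma\in\Gamma}\varepsilon(\gamma^{-1}D)\,\gamma v.
\]
By Lemma \ref{proper} the sum is finite and $c_v(C)=v$. Being a locally finite sum of harmonic chains, $c_v$ is harmonic. Moreover, $c_v(\gamma D)=\gamma c_v(D)$ for $\gamma\in\Gamma$. By Remark \ref{criterion} it suffices to show that $c_v$ is supported on finitely many $\Gamma$-orbits.

Group the terms of $c_v(D)$ according to the chamber $D'=\gamma^{-1}D$ of $\A$. Each group is of the form $\pm\gamma\tr_{\Gamma_{D'}}v$. It is therefore enough to prove that $\tr_{\Gamma_{D'}}v=0$ for all but finitely many chambers $D'\subseteq\A$.

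Let $P=LN$ be one of the finitely many maximal proper parabolic subgroups containing $T$. The group $\Gamma\cap N$ is the product of the groups $x_\alpha(\varpi^{-1}k[\varpi^{-1}])$ over the roots of $N$. Since $K=\varpi^{-1}k[\varpi^{-1}]\oplus\oo$, it is a lattice in $N$. By Theorem \ref{traces} there is an integer $n$ with $\tr_{\Gamma\cap N_n}v=0$. There is a constant $b$ such that $N_n$ fixes every chamber of $\A$ on which all roots of $N$ are at least $b$. We choose $n$ and $b$ so that they work for all $P$ at once.

Any chamber $D'\subseteq\A$ lies in a Weyl chamber with apex $x_0$. With finitely many exceptions for $D'$, some simple root $\alpha$ of this Weyl chamber is at least $b$ on $D'$. Let $P$ be the maximal parabolic subgroup for which the roots of $N$ are the positive roots involving $\alpha$. All of them are at least $b$ on $D'$. Hence $\Gamma\cap N_n\subseteq\Gamma_{D'}$ and $\tr_{\Gamma_{D'}}v=0$.
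\end{proof}

\section{The classification}\label{section_3}

\subsection{Harmonic chains and parabolic induction}

Let $P=LN$ be as in \S\ref{ordinary} and assume $L\neq T$. The notions of \S\ref{bounded_chains} apply to $L$ and its semisimple building $\BT_L$, whose dimension we denote by $d_L$. The subcomplex $\Y=L\A$ of $\BT$ is $L$-equivariantly isomorphic to $\BT_L\times\mathbb{R}^{d-d_L}$. The projection $\mathrm{pr}:\Y\to\BT_L$ maps each chamber of $\Y$ into a chamber of $\BT_L$, and we take the chamber $C_L$ containing $\mathrm{pr}(C)$ as the base chamber. By the Iwasawa decomposition, every chamber of $\BT$ is $N$-conjugate to exactly one chamber of $\Y$. The stabilizer $N_D$ of a chamber $D$ in $N$ is compact and open.

\begin{prop}\label{induction}
Let $\tau$ be an irreducible admissible representation of $L$. If $\pi$ is a non-zero quotient of $\Ind_{\Pbar}^G(\tau)$ then $\dim\pi^\har\geq\dim\tau^\har$.
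\end{prop}
\begin{proof}
Let $c_L$ be a bounded harmonic chain on $\BT_L$ with values in $\tau$. Its product with the fundamental class of $\mathbb{R}^{d-d_L}$ is a locally finite $d$-cycle on $\Y$. Subdividing it and extending it by zero we obtain a harmonic chain $c'$ on $\BT$ with values in $\tau$. For a chamber $D\subseteq\Y$, the value $c'(D)$ is up to sign the value of $c_L$ on the chamber containing $\mathrm{pr}(D)$.

For any chamber $D$ of $\BT$ define a function $c(D):N\to\tau$ by
\[
c(D)(n)=c'(n^{-1}D).
\]
Then $c(nD)=nc(D)$ for $n\in N$, and $c(D)=1_{N_D}\otimes c'(D)$ for $D\subseteq\Y$. In particular, $c$ takes values in $\C_c^\infty(N,\tau)\subseteq\Ind_{\Pbar}^G(\tau)$. It is harmonic because $D\mapsto c'(n^{-1}D)$ is harmonic for each $n$.

The group $L$ has finitely many orbits on the chambers of $\Y$. Representatives $D_1,\ldots,D_r$ of these also represent the $P$-orbits of chambers of $\BT$. For $n\in N$ and $m\in L$ we have
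\[
(nm)^{-1}c(nmD_i)=1_{N_{D_i}}\otimes m^{-1}c'(mD_i).
\]
These vectors span a finite dimensional space because $c_L$ is bounded. By Remark \ref{criterion}, $c$ is bounded. Since $c(C)=\pm 1_{N_C}\otimes c_L(C_L)$, the space $\pi^\har$ contains the image of $1_{N_C}\otimes\tau^\har$. We conclude by Lemma \ref{injective}.
\end{proof}

\subsection{Subquotients of principal series}

The arguments of this subsection work over any nonarchimedean local field. The next lemma is a variant of the comparison between compact and parabolic induction due to Barthel-Livn\'e and Herzig (cf.\ \cite{BL}, \cite{Her}).

Let $P=LN$ and $z$ be as in \S\ref{ordinary}. Let $J$ be a principal congruence subgroup of $\GG(\oo)$, with Iwahori decomposition $J=J_NJ_LJ_{\Nbar}$. For $a\in R^\times$ let $W_{J,a}$ be the cokernel of the injective endomorphism $z-a$ of $\ind_{J_L}^L(R)$.

\begin{lem}\label{localization}
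The representation $\Ind_{\Pbar}^G(W_{J,a})$ is perfect.
\end{lem}
\begin{proof}
Put $X=R[G/J]$ and $Y=\C_c^\infty(G/J_L\Nbar,R)\cong\Ind_{\Pbar}^G(\ind_{J_L}^L(R))$. Let $\rho$ be the automorphism $1_S\mapsto 1_{Sz}$ of $Y$. By the exactness of parabolic induction, $\Ind_{\Pbar}^G(W_{J,a})$ is the cokernel of an injective endomorphism $\rho-a'$ of $Y$ with $a'\in R^\times$. Define $G$-equivariant maps $\theta:X\to X$ and $\phi:X\to Y$ by
\[
\theta(1_{gJ})=1_{gJzJ}=\sum_{u\in J_N/zJ_Nz^{-1}}1_{guzJ}\qquad\mbox{and}\qquad\phi(1_{gJ})=1_{gJ\Nbar}.
\]
The Iwahori decomposition gives $\phi\theta=\rho\phi$. We claim that $\phi$ induces an isomorphism $X[\theta^{-1}]\to Y$.

The element $\rho^{-n}\phi(1_{gz^nJ})$ is the characteristic function of $g(z^nJ_Nz^{-n})J_L\Nbar$. As $g$ and $n$ vary these functions span $Y$, because $G/J_L\Nbar$ is covered by translates of the open subset $NJ_L\Nbar/J_L\Nbar\cong N$. This proves surjectivity.

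Now let $f=\sum_ia_i1_{g_iJ}$ with $\phi(f)=0$. The element $\theta^n(f)$ is a linear combination of functions $1_{yJ}$ with $y\in\bigcup_ig_iJ_Nz^n$. Suppose that $yJ\Nbar$ and $y'J\Nbar$ meet for two such elements. After changing $y$ and $y'$ within their $J$-cosets we may write $y=g_iuz^n$ and $y'=g_ju'z^n$ with $u,u'\in J_N$ and $yJ_L\Nbar=y'J_L\Nbar$. Then $b=(u')^{-1}g_j^{-1}g_iu$ lies in a compact subset of $J_L\Nbar$ which does not depend on $n$. If $n$ is large this implies $(y')^{-1}y=z^{-n}bz^n\in J$. Thus, for large $n$ the distinct cosets occurring in $\theta^n(f)$ have disjoint images in $G/J_L\Nbar$. Since $\phi(\theta^n(f))=0$ we get $\theta^n(f)=0$, proving the claim.

The operator $\theta$ is invertible on the kernel and on the cokernel of $\theta-a'$. These are therefore unchanged by the localization, and we obtain an exact sequence $0\to X\to X\to\Ind_{\Pbar}^G(W_{J,a})\to 0$. Now apply Lemma \ref{perfect}.
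\end{proof}

\begin{prop}\label{principal}
Every irreducible subquotient of a principal series representation is of type $\FP_\infty$.
\end{prop}
\begin{proof}
Let $\chi$ be a character of $L$ and put $a=\chi(z)$. By Lemma \ref{perfect}, applied to $L$, the representations $\chi$ and $W_{J,a}$ are perfect. Any perfect representation of $L$ on which $z$ acts by $a$ is finitely generated, hence is a quotient of a finite direct sum of copies of some $W_{J,a}$. The kernel is again perfect, with $z$ acting by $a$. Thus $\chi$ has a resolution by such direct sums. Inducing it and using Lemma \ref{localization} we see that $\Ind_{\Pbar}^G(\chi)$ is perfect.

In the notation of (C1), all representations $\Ind_Q^G(\chi)$ are therefore perfect. By descending induction on $Q$ and Lemma \ref{perfect} (i), so are all $I(\chi,Q)$. They have central characters, so that Lemma \ref{perfect} (iii) applies.
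\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $K$ be a local field of characteristic $p$ and let $G$ be the group of $K$-points of a split connected reductive group of semisimple rank $d\geq 1$. For an irreducible admissible representation $\pi$ of $G$ over $R$ the following statements are equivalent.
\begin{enumerate}[label=(\roman*),wide]
\item $\pi$ is of type $\FP_\infty$.
\item $\pi$ embeds into a smooth representation of type $\FP_d$.
\item $\pi^\har$ is finite dimensional.
\item $\pi$ is a subquotient of a principal series representation.
\end{enumerate}
\end{thm}
\begin{proof}
Trivially (i) implies (ii). If $\pi\subseteq V$ then $\pi^\har\subseteq V^\har$, so that (ii) implies (iii) by Proposition \ref{finite_har}. By Proposition \ref{principal}, (iv) implies (i).

Assume (iii). Among the parabolic subgroups $P=LN$ with $T\subseteq L$ such that $\pi$ is a quotient of $\Ind_{\Pbar}^G(\tau)$ for some irreducible admissible $\tau$, choose a minimal one. Note that $P=G$ is allowed. If $L=T$ then $\tau$ is a character and we are done. Otherwise, minimality, the transitivity of induction and Proposition \ref{ord} show that $\tau$ is $Q$-nilpotent for every proper parabolic subgroup $Q\supseteq T$ of $L$. Theorem \ref{poincare}, applied to $L$, gives $\tau^\har=\tau$. By Proposition \ref{induction}, $\tau$ is finite dimensional.

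The kernel of $\tau$ is thus open and normal in $L$. Conjugation by $T$ shows that it contains all root subgroups of $L$. Hence $\tau$ factors through an abelian group and is a character. Then $\Ind_{\Pbar}^G(\tau)$ embeds into a principal series representation, and (iv) follows.
\end{proof}

\begin{cor}\label{no_SS}
Let $\F$ be a $G$-equivariant coefficient system on $\BT$ with finite dimensional smooth stalks. If $H_i(\BT,\F)=0$ for $0<i<d$ then every irreducible admissible subrepresentation of $H_0(\BT,\F)$ is a subquotient of a principal series representation. In particular, none of them is supersingular.
\end{cor}
\begin{proof}
The chain complex of $\F$ shows that $H_0(\BT,\F)$ is of type $\FP_d$.
\end{proof}

The corollary applies to the systems $\F(M)$ of \cite{Koh} with $M$ finite dimensional, whenever they are acyclic. It also applies to the fixed point systems of an admissible representation at any level. Hence the augmented Schneider-Stuhler complex of a supersingular representation is never exact, however deep the level is chosen.

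\section{Applications to automorphic forms}\label{section_4}

Let $E$ be a global function field of characteristic $p$ with ring of adeles $\Ad$, and let $\GG$ be a split connected reductive group over $E$ which is not a torus. For a place $v$ we denote by $E_v$ the completion, by $\oo_v$ its valuation ring and by $\Ad^v$ the ring of adeles away from $v$. Let $\mathcal{S}$ be the space of functions $\GG(E)\backslash\GG(\Ad)\to R$ which are right invariant under some compact open subgroup. The group $\GG(\Ad)$ acts on it by right translation.

Fix a proper parabolic subgroup $P=LN$ of $\GG$ and a cocharacter $\mu$ as in \S\ref{ordinary}. For each place $w$ we obtain an element $z_w\in\GG(E_w)$ and a Hecke operator $h_w$ on the $N(\oo_w)$-invariants of $\mathcal{S}$.

\begin{thm}\label{global}
Let $v\neq w$ be two places and let $a\in R^\times$. The $\GG(E_v)$-representation
\[
\{f\in\mathcal{S}^{N(\oo_w)}\;|\;h_w(f)=af\}
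\]
has no non-zero $P$-nilpotent subrepresentation. In particular, it has no admissible supersingular subrepresentation.
\end{thm}
\begin{proof}
Suppose that $V$ is such a subrepresentation and let $0\neq f\in V$. By weak approximation on the flag variety, $\GG(\Ad^v)=\GG(E)P(\Ad^v)\mathcal{K}$ for every open subgroup $\mathcal{K}$ of $\GG(\Ad^v)$. Replacing $f$ by a $\GG(E_v)$-translate we may therefore assume $f(b)\neq 0$ for some $b\in P(\Ad^v)$.

Choose a compact open subgroup $\mathcal{U}=N(\oo_w)\times\mathcal{U}'$ of $N(\Ad^v)$ fixing $f$. Let $\Lambda$ be the group of all $\gamma\in N(E)$ whose component $\gamma^v$ away from $v$ lies in $b\,\mathcal{U}b^{-1}$. Since $N^j(E)$ is discrete and cocompact in $N^j(\Ad)$ for all $j$, the map $\gamma\mapsto\gamma_v$ identifies $\Lambda$ with a lattice in $N(E_v)$. By Theorem \ref{traces} there is a finite subgroup $S\subseteq\Lambda$ with
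\begin{equation}\label{zero}
\sum_{s\in S}s_vf=0.
\end{equation}
Let $u(\gamma)\in N(\oo_w)$ be the $w$-component of $b^{-1}\gamma^vb$. The homomorphism $u:\Lambda\to N(\oo_w)$ is injective, and its image is dense by strong approximation for $N$. Since $f$ is right invariant under $\mathcal{U}'$ and left invariant under $\gamma$, we have
\begin{equation}\label{move}
f(b\,u(\gamma)z_w^n)=f(\gamma^vbz_w^n)=(\gamma_v^{-1}f)(bz_w^n).
\end{equation}

The group $z_w^nN(\oo_w)z_w^{-n}$ is contained in the $n$-th congruence subgroup of $N(\oo_w)$. The latter is normal and meets $u(S)$ trivially if $n$ is large. For such $n$, the group $S$ acts freely on $N(\oo_w)/z_w^nN(\oo_w)z_w^{-n}$. By density, its orbits have representatives $u(\gamma_1),\ldots,u(\gamma_r)$ with $\gamma_i\in\Lambda$. Now (\ref{move}) and (\ref{zero}) give
\[
a^nf(b)=h_w^n(f)(b)=\sum_{i=1}^r\sum_{s\in S}f(b\,u(s\gamma_i)z_w^n)=\sum_{i=1}^r\Big(\gamma_{i,v}^{-1}\sum_{s\in S}s_v^{-1}f\Big)(bz_w^n)=0.
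\]
This is a contradiction. The final assertion follows from Proposition \ref{ord}.
\end{proof}

Let $\Pi\subseteq\mathcal{S}$ be an irreducible admissible representation of $\GG(\Ad)$. For each place $v$ it contains an irreducible admissible representation $\pi_v$ of $\GG(E_v)$. The sum of all copies of $\pi_v$ in $\Pi$ is stable under $\GG(\Ad)$, hence is equal to $\Pi$. We call $\pi_v$ the local component of $\Pi$ at $v$.

\begin{cor}\label{all_places}
Let $\Pi\subseteq\mathcal{S}$ be irreducible and admissible.
\begin{enumerate}[label=(\roman*),wide]
\item Whether $\pi_v$ is a quotient of a representation induced from an irreducible admissible representation of $L(E_v)$ along $\Pbar$ does not depend on $v$.
\item If one local component of $\Pi$ is supersingular then all of them are.
\end{enumerate}
\end{cor}
\begin{proof}
If $\pi_w$ is such a quotient then $h_w$ has an eigenvector in $\Pi$ with non-zero eigenvalue, by Proposition \ref{ord}. By Theorem \ref{global} the representation it generates at $v\neq w$ is not $P$-nilpotent. Hence $\pi_v$ is not $P$-nilpotent, and Proposition \ref{ord} gives (i).

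Assume that $\pi_v$ is supersingular and that $\pi_w$ is not. By (i) and (C2) there is a simple factor $\GG'$ of $\tilde{\GG}$ such that $\GG'(E_w)$ acts trivially on $\Pi$. Its image in $\GG(\Ad)$ is normal, so that the functions in $\Pi$ are also left invariant under it. By strong approximation, $\GG'(E)\GG'(E_w)$ is dense in $\GG'(\Ad)$. The functions in $\Pi$ are therefore invariant under $\GG'(\Ad)$, first on the left and then, by normality, on the right. Thus $\pi_v$ is trivial on the unipotent radical of a proper parabolic subgroup, and it embeds into the corresponding induced representation. This contradicts the supersingularity of $\pi_v$.
\end{proof}

\begin{cor}\label{GL2}
Let $\GG=\GL_2$, let $w$ be a place and let $T_w$ be the usual Hecke operator on the $\GL_2(\oo_w)$-invariants of $\mathcal{S}$. If $a\in R^\times$ then the eigenspace $\ker(T_w-a)$ contains no admissible supersingular representation of $\GL_2(E_v)$ for any place $v\neq w$.
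\end{cor}
\begin{proof}
Let $P$ be the upper triangular Borel subgroup, let $\varpi_w$ be a uniformizer at $w$, and put $z_w=\mathrm{diag}(\varpi_w,1)$ and $z_w'=\mathrm{diag}(1,\varpi_w)$. On spherical vectors we have $T_w=h_w+z_w'$, and $h_wz_w'=0$ because the order of the residue field is zero in $R$. Hence $h_w$ maps $\ker(T_w-a)$ to $\ker(h_w-a)$, and it does so $\GL_2(E_v)$-equivariantly.

Let $\pi$ be an admissible supersingular subrepresentation of $\ker(T_w-a)$. By Theorem \ref{global} we have $h_w(\pi)=0$, whence $z_w'f=af$ for all $f\in\pi$. Thus $f$ is fixed by $\GL_2(\oo_w)$ and by its conjugate under $z_w'$, and therefore by $\SL_2(E_w)$. As in the proof of Corollary \ref{all_places}, it follows that $\SL_2(E_v)$ acts trivially on $\pi$. This is a contradiction.
\end{proof}

For example, let $a_w$ be the trace of Frobenius of an elliptic curve over $E$ at a place $w$ of good ordinary reduction. Then $a_w$ is non-zero in $R$. The corollary applies at every other place $v$, including those at which the curve has supersingular reduction.

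\end{document}
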